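\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{claim*}{Claim}

\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\vp}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Banach spaces of bounded distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46B20, 46B03, 46B06}
\keywords{Distortion, asymptotic $\ell_p$ space, cotype, Szlenk index,
compact families}

\begin{abstract}
We prove that every infinite-dimensional Banach space contains an
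arbitrarily distortable subspace, a copy of $\ell_1$, or a subspace
with an unconditional, strongly asymptotic $c_0$ basis, and hence with
summable Szlenk index. In particular, a space of finite cotype either
is hereditarily $\ell_1$ or has an arbitrarily distortable subspace.
We also show that every superreflexive space with an unconditional
finite-dimensional decomposition is arbitrarily distortable.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

Much of the structure theory of Banach spaces consists of turning a
qualitative hypothesis into norm estimates in a coordinate system. For
embedding problems this has been done with great precision. Freeman,
Odell, Schlumprecht and Zs\'ak \cite{FOSZ}, extending \cite{OSZ},
showed that a separable space has Szlenk index at most
$\omega^{\alpha\omega}$ exactly when it embeds into a space with a
finite-dimensional decomposition (FDD) whose blocks have upper
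estimates from a Tsirelson space $T_{\alpha,c}$. In this paper we ask
which estimates follow from the hypothesis that equivalent norms can
be stabilized on subspaces.

All spaces and subspaces are real and infinite-dimensional. A Banach
space $X$ is \emph{$\lambda$-distortable} if it has an equivalent norm
$|\cdot|$ such that
$$\sup\{|y|/|z|:\ y,z\in S_Y\}\geq\lambda
\quad\text{for every subspace }Y\subset X.$$
It is \emph{distortable} if this holds for some $\lambda>1$, and
\emph{arbitrarily distortable} if it holds for all $\lambda$. James
\cite{J} proved that a space containing $c_0$ or $\ell_1$ is not
distortable. Schlumprecht \cite{S} built the first arbitrarily
distortable space, and Odell and Schlumprecht \cite{OS} used it to
show that $\ell_p$ is arbitrarily distortable for $1<p<\infty$.
Together with a theorem of Milman \cite{Mi}, this shows that a space
containing neither $c_0$ nor $\ell_1$ has a distortable subspace.

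Milman and Tomczak-Jaegermann \cite{MT} asked whether such a space has
an arbitrarily distortable subspace. They proved that a space without
arbitrarily distortable subspaces contains an asymptotic $\ell_p$
space for some $1\leq p\leq\infty$. Tomczak-Jaegermann \cite{TJ}
showed that it also contains an unconditional basic sequence. Combined
with work of Maurey \cite{Ma}, this answered the question for spaces
of nontrivial type. Since then attention has centered on asymptotic
$\ell_1$ spaces, of which the $T_{\alpha,c}$ are the basic examples;
see \cite{OTW,OT,DLT}. Our main result disposes of all the cases
$p<\infty$. The terminology is explained in Section~\ref{S2}.

\begin{thm}\label{T1}
Every Banach space has a subspace $Y$ with one of the following
properties.
\begin{enumerate}
\item[(a)] $Y$ is arbitrarily distortable.
\item[(b)] $Y$ is isomorphic to $\ell_1$.
\item[(c)] $Y$ has an unconditional, strongly asymptotic $c_0$ basis.
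\end{enumerate}
\end{thm}

The spaces $\ell_2$, $\ell_1$ and $c_0$ show that no alternative can
be omitted. We make no assertion about the distortion of the spaces
in~(c). They contain $\ell_\infty^n$'s uniformly and have summable
Szlenk index, so the question of \cite{MT} has a positive answer in
several large classes.

\begin{cor}\label{C1}
Assume that $X$ does not contain $\ell_1$. Then every subspace of $X$
has an arbitrarily distortable subspace in each of the following
cases.
\begin{enumerate}
\item[(i)] $X$ has finite cotype.
\item[(ii)] $X$ has an asymptotic $\ell_p$ basis for some
$1\leq p<\infty$.
\item[(iii)] No subspace of $X$ has summable Szlenk index. This holds,
for instance, if all subspaces have Szlenk index greater than
$\omega$.
\end{enumerate}
In particular, a space of finite cotype has no arbitrarily distortable
subspace if and only if each of its subspaces contains $\ell_1$.
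\end{cor}

The proof of Theorem~\ref{T1} has two independent parts. The first
strengthens the theorem of \cite{MT} from successive vectors to
disjointly supported ones.

\begin{thm}\label{T2}
A Banach space without arbitrarily distortable subspaces contains an
unconditional basic sequence which is strongly asymptotic $\ell_p$ for
some $1\leq p\leq\infty$.
\end{thm}

The second part is a method of distortion which needs no formula for
the norm. In a reflexive space with an unconditional FDD we cut each
vector and each functional along an increasing sequence of compact
families. From the positions of the cuts we compute an integer, the
\emph{colour}, for each coordinate. Where a functional acts on a
vector, their colours essentially agree, so colours can be detected by
seminorms. The estimate on disjoint vectors from Theorem~\ref{T2} is
then used to produce vectors of a prescribed colour.

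For superreflexive spaces this method distorts the whole space. Maurey
\cite{Ma} asked whether uniformly convex Banach lattices are
arbitrarily distortable, and noted that his argument leaves this open
even for spaces with an unconditional basis. We settle that case.

\begin{thm}\label{T3}
Every superreflexive space with an unconditional FDD is arbitrarily
distortable. The same holds for every separable superreflexive space
with the unconditional tree property.
\end{thm}

For $\ell_2$ this gives a proof of the theorem of \cite{OS} which uses
no auxiliary space. By contrast, the proofs in \cite{OS} and \cite{Ma}
transfer asymptotic sets from Schlumprecht's space.

Several of our tools have earlier sources. The plan of the proof of
Theorem~\ref{T2}, a transfinite induction with a uniform constant
followed by an index argument in the manner of Bourgain \cite{B}, is
the one used for unconditionality in \cite{TJ}. Multiplicative
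behaviour of stabilized constants is exploited in \cite{OTW}. The
vectors in Lemma~\ref{Lsel} are relatives of the repeated averages of
\cite{AA,AMT}. The two-stage construction in Proposition~\ref{Pcol}
follows the pattern of the rapidly increasing sequences of
\cite{S,GM,OS}.

\section{Definitions and lemmas}\label{S2}

Let $X$ have a $1$-unconditional basis or FDD. For $x\in X$ and
$A\subset\N$ we write $Ax$ for the restriction of $x$ to $A$. A
\emph{block} is a nonzero finitely supported vector, and $x<y$ means
$\max\supp x<\min\supp y$. A \emph{block subspace} is the closed span
$[y_i]$ of normalized blocks $y_1<y_2<\dots$. We write $Z\prec Y$ if
$Z$ is a block subspace contained in $Y$. For blocks, $x\to\infty$
means $\min\supp x\to\infty$, and ``far out'' refers to large
$\min\supp x$.

Every subspace contains arbitrarily small perturbations of block
subspaces. It therefore suffices to verify distortion on block
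subspaces.

\begin{defn}
Let $1\leq p\leq\infty$. Vectors $x_1,\dots,x_n$ satisfy the
\emph{$\ell_p$ estimate with constant $C$} if
$$C^{-1}\big\|(\|x_j\|)_j\big\|_p\leq\Big\|\sum_{j}x_j\Big\|
\leq C\big\|(\|x_j\|)_j\big\|_p.$$
A basis is \emph{asymptotic $\ell_p$} with constant $C$ if for each
$n$ there is an $N$ such that this estimate holds for any collection
of at most $n$ successive blocks supported after $N$. It is
\emph{strongly asymptotic $\ell_p$} \cite{DFKO} if the same is true
for disjointly supported blocks. For $p=\infty$ we also write $c_0$ in
place of $\ell_p$.
\end{defn}

We need two known results on distortion.

\begin{thm}\label{Tknown}
Assume that $X$ has no arbitrarily distortable subspace.
\begin{enumerate}
\item[(a)] {\rm\cite{TJ}} $X$ contains an unconditional basic
sequence.
\item[(b)] {\rm(\cite{MT}, see also \cite{Ma})} If $X$ has a basis,
then some block basis of it is asymptotic $\ell_p$ for some
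$1\leq p\leq\infty$.
\end{enumerate}
\end{thm}

\begin{defn}
A space with a basis has \emph{$D$-bounded distortion} if for every
block subspace $Y$ and every equivalent norm $|\cdot|$ on $Y$ there is
$Z\prec Y$ such that $|y|\leq D|z|$ for all $y,z\in S_Z$.
\end{defn}

This property passes to block subspaces. The next lemma is standard
(see \cite{Ma,OTW}).

\begin{lem}\label{Lstab}
Let $X$ have a basis.
\begin{enumerate}
\item[(a)] If $X$ has no arbitrarily distortable subspace, then some
block subspace has $D$-bounded distortion for some $D<\infty$.
\item[(b)] Let $\phi_n$, $n\in\N$, be functions from the block
subspaces to $[0,\infty)$ such that $\phi_n(Z)\leq\phi_n(Y)$ whenever
all but finitely many basis vectors of $Z$ lie in $Y$. Then every
block subspace contains a block subspace $Y$ which \emph{stabilizes}
them, that is, $\phi_n(Z)=\phi_n(Y)$ for all $n$ and all $Z\prec Y$.
\end{enumerate}
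\end{lem}

\begin{proof}
If (a) fails, there are $Y_1\succ Y_2\succ\dots$ with $Y_n$
$n$-distortable. A diagonal block subspace has, for each $n$, a
finite-codimensional subspace inside $Y_n$. It is thus arbitrarily
distortable.

For (b), let $(n_j)$ list every integer infinitely often. Choose
$Y_j\prec Y_{j-1}$ with
$\phi_{n_j}(Y_j)\leq2^{-j}+\inf_{Z\prec Y_{j-1}}\phi_{n_j}(Z)$, and
take a diagonal subspace.
\end{proof}

By a \emph{family} we mean a nonempty collection $\cF$ of finite
subsets of $\N$ which is closed under taking subsets and is compact in
$\{0,1\}^\N$. Compactness here says that no infinite set has all its
initial segments in $\cF$. Thus $\cF$ is a well-founded tree under end
extension, and has a countable \emph{rank}. A family is
\emph{spreading} if it contains $\{b_1<\dots<b_r\}$ whenever it
contains $\{a_1<\dots<a_r\}$ and $a_j\leq b_j$ for all $j$. The
Schreier families \cite{AA} are spreading and have arbitrarily large
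countable rank.

Let $\cA_n$ be the family of sets with at most $n$ elements, and let
$m\cF$ be the family of unions of $m$ members of $\cF$. For $q\in\N$
put
$$\partial_q\cF=\{\emptyset\}\cup\{A\subset(q,\infty):\
\{s\}\cup A\in\cF\text{ for some }s\leq q\}.$$
The rank of a finite union of trees is the largest of their ranks.
Hence, if $\cF\neq\{\emptyset\}$, then $\partial_q\cF$ has smaller
rank than $\cF$. If $\cF$ is spreading, so are $m\cF$ and
$\partial_q\cF$.

Given families $\cH$ and $(\cG_q)_{q\in\N}$, let $\cH[(\cG_q)]$
consist of all subsets of sets of the form
$$\bigcup_{q\in H}(\{q\}\cup G_q),\qquad
H\in\cH,\quad G_q\in\cG_q,\quad G_q\subset[q,\infty).$$
This union is finite and depends continuously on $(H,(G_q))$, so
$\cH[(\cG_q)]$ is a family. We write $\cH[\cG]$ if all the $\cG_q$
equal $\cG$.

We first prepare the proof of Theorem~\ref{T2}. Until the end of
Proposition~\ref{Pind}, $X$ has a normalized $1$-unconditional basis
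which is asymptotic $\ell_p$ with constant $C$, and $X$ has
$D$-bounded distortion.

\begin{defn}
Let $\cF$ be a spreading family, $M\in\N$ and $Y\prec X$. A tuple
$(x_s)_{s=1}^M$ is an \emph{$(\cF,M)$-system in $Y$} if there are
blocks $u_1<\dots<u_r$ in $Y$ with
$\{\min\supp u_j:2\leq j\leq r\}\in\cF$, and a partition of
$\{1,\dots,r\}$ into possibly empty sets $I_1,\dots,I_M$, such that
$x_s=\sum_{j\in I_s}u_j$ for each $s$.
\end{defn}

There is an equivalent description by linear maps. For
$\pi:\N\to\{1,\dots,M\}$ let
$J(\pi)=\{\ell>1:\pi(\ell)\neq\pi(\ell-1)\}$. If $Y=[y_i]$, we say
that $\pi$ \emph{splits} the block $x=\sum a_iy_i$ into the vectors
$$x_s=\sum_{\pi(\min\supp y_i)=s}a_iy_i,\qquad 1\leq s\leq M.$$
The $(\cF,M)$-systems in $Y$ are exactly the splittings of blocks of
$Y$ by maps with $J(\pi)\in\cF$. Indeed, given a system, let $\pi$
change value only at the points $\min\supp u_j$, $j\geq2$. Conversely,
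given $\pi$ and $x$, let the $u_j$ be the sums over the maximal runs
of nonzero terms of $x$ which receive the same value. For $j\geq2$ the
set $J(\pi)$ meets $(\min\supp u_{j-1},\min\supp u_j]$, and $\cF$ is
spreading.

For a block $x\in Y$, let $N^+(x)$ and $N^-(x)$ be the maximum and the
minimum of $\|(\|x_s\|)_s\|_p$ over the $(\cF,M)$-systems in $Y$ with
sum $x$. Set $N^\pm(0)=0$. Then
$$M^{-1}\|x\|\leq N^-(x)\leq\|x\|\leq N^+(x)\leq M\|x\|.$$
With $x$ ranging over the blocks of $Y$, put
\begin{gather*}
K^+(Y,\cF,M)=\limsup_{x\to\infty}\frac{N^+(x)}{\|x\|},\qquad
K^-(Y,\cF,M)=\limsup_{x\to\infty}\frac{\|x\|}{N^-(x)},\\
K^\pm(Y,\cF)=\sup_{m,M}K^\pm(Y,m\cF,M).
\end{gather*}
A system in $Z\prec Y$ is a system in $Y$, so these quantities are
monotone in the sense of Lemma~\ref{Lstab}(b).

\begin{lem}\label{Lsq}
Assume that $Y$ stabilizes $K^\pm(\cdot,m\cF,M)$ for all $m$ and $M$.
If $K^\pm(Y,\cF)<\infty$, then $K^\pm(Y,\cF)\leq D$.
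\end{lem}

\begin{proof}
Fix $\cG=m\cF$ and $M$. It suffices to show that
\begin{equation}\label{Esq}
K^\pm(Y,(M+1)\cG,M^2)\geq D^{-1}K^\pm(Y,\cG,M)^2,
\end{equation}
since taking suprema then gives $K^\pm(Y,\cF)^2\leq DK^\pm(Y,\cF)$.
Below, $N^\pm$ always refer to $(\cG,M)$-systems in $Y$.

We first note that systems can be composed. Let $(x_s)$ be a
$(\cG,M)$-system in $Y$ given by a map $\pi$. Let $z_s\in Y$ with
$\supp z_s\subset\supp x_s$, and split each $z_s$ into $M$ parts by a
map $\pi_s$ with $J(\pi_s)\in\cG$. The resulting $M^2$ vectors are the
splitting of $\sum z_s$ by
$\ell\mapsto(\pi(\ell),\pi_{\pi(\ell)}(\ell))$. So they form an
$((M+1)\cG,M^2)$-system.

Let $K=K^+(Y,\cG,M)$ and let $\vp>0$ be small. The function $N^+$ is a
supremum of seminorms, one for each $\pi$, so it extends to an
equivalent norm on $Y$. Choose $Z\prec Y$ for this norm as in the
definition of $D$-bounded distortion. Since $K^+(Z,\cG,M)=K$, we have
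$N^+\geq(K/D)\|\cdot\|$ on $Z$. For the same reason there are
$(\cG,M)$-systems $(x_s)$ in $Z$, arbitrarily far out, with
$\|(\|x_s\|)\|_p\geq(K-\vp)\|\sum x_s\|$. Split each $x_s$ so as to
attain $N^+(x_s)$. This proves \eqref{Esq} for $K^+$.

Now let $K=K^-(Y,\cG,M)$. The formula
$|x|=\inf\{\sum_jN^-(z_j):x=\sum_jz_j\}$, with finite sums of blocks
of $Y$, defines an equivalent norm on $Y$ which is at most $N^-$. As
before we find $Z\prec Y$ on which $|\cdot|\leq(D/K)\|\cdot\|$. We
also find $(\cG,M)$-systems $(x_s)$ in $Z$, arbitrarily far out, with
$\|\sum x_s\|\geq(K-\vp)\|(\|x_s\|)\|_p$.

Each $x_s$ is a convex combination of vectors $z\in Y$ with
$N^-(z)\leq(D/K+\vp)\|x_s\|$. Restriction to $\supp x_s$ preserves $Y$
and does not increase $N^-$, so we may assume that these vectors are
supported in $\supp x_s$. By convexity we can choose one of them,
$z_s$, for each $s$, so that $\|\sum z_s\|\geq\|\sum x_s\|$. Split
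each $z_s$ so as to attain $N^-(z_s)$. This proves \eqref{Esq} for
$K^-$.
\end{proof}

\begin{prop}\label{Pind}
For each spreading family $\cF$, every block subspace of $X$ contains
a block subspace $Y$ with $K^\pm(Y,\cF)\leq D$.
\end{prop}

\begin{proof}
We use induction on the rank of $\cF$. The case $\cF=\{\emptyset\}$ is
trivial. Otherwise, the induction hypothesis and a diagonalization
give $Y=[y_i]$ with $K^\pm(Y,\partial_q\cF)\leq D$ for all $q$. Write
$q_i=\min\supp y_i$. After passing to a subsequence we may assume, for
every $i$, that all $(i\,\partial_{q_i}\cF,i)$-systems in $[y_j:j>i]$
satisfy the $\ell_p$ estimate with constant $2D$.

Fix $m$ and $M$, and put $i_0=\max(m,M)$. Let $x$ be a block of
$[y_j:j\geq i_0]$. Split it into $(x_s)_{s\leq M}$ by a map $\pi$ with
$J(\pi)=P_1\cup\dots\cup P_m$, where $P_t\in\cF$. Mark the index
$i_0$. For each nonempty $P_t$, mark also the least $i\geq i_0$ with
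$q_i\geq\min P_t$. Write $x$ as a sum of at most $2m+2$ successive
pieces $x^j$: the terms with marked indices, the parts strictly
between consecutive marked indices, and the part after the last one.

Let $(x^j_s)_s$ be the splitting of $x^j$ by $\pi$. We claim that it
satisfies the $\ell_p$ estimate with constant $2D$. This is clear if
$x^j$ is a single term. Suppose that $x^j$ lies between consecutive
marked indices $i<i'$. Only the jumps of $\pi$ in $(q_i,q_{i'-1}]$ are
then relevant. If $P_t$ meets this interval, its marked index is at
most $i'-1$, hence at most $i$. So $\min P_t\leq q_i$, and
$P_t\cap(q_i,\infty)\in\partial_{q_i}\cF$. Thus $(x^j_s)_s$ is an
$(m\,\partial_{q_i}\cF,M)$-system in the span of $y_{i+1},y_{i+2},\dots$,
and the claim follows because $i\geq i_0$. The last piece is treated
in the same way.

If $x$ is far enough out, both $x=\sum_jx^j$ and $x_s=\sum_jx^j_s$
satisfy the $\ell_p$ estimate with constant $C$. Comparing $\|x\|$ and
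$\|(\|x_s\|)_s\|_p$ with $\|(\|x^j_s\|)_{j,s}\|_p$, we get
$K^\pm(Y,\cF)\leq2C^2D$. Now pass to a stabilizing block subspace and
apply Lemma~\ref{Lsq}.
\end{proof}

We turn to the colouring. For the rest of this section, $X$ is a
reflexive space with a $1$-unconditional FDD, and we assume the
following.
\begin{equation}\label{Ecot}
\begin{minipage}{0.8\textwidth}
For every $\eta>0$ there is an $n$ such that any $n$ disjointly
supported vectors of norm at least $\eta$ have a sum of norm greater
than~$1$.
\end{minipage}
\end{equation}
The FDD of $X$ and the dual FDD of $X^*$ are $1$-unconditional and
boundedly complete. The coordinates of $x\in X$ and $f\in X^*$ satisfy
$\sum_\ell|f_\ell(x_\ell)|\leq\|f\|\|x\|$.

For a finite set $P\subset\N$ and $\ell\in\N$, let $P(\ell)$ be the
largest element of $P\cap[1,\ell]$, or $0$ if there is none. A
condition in braces denotes the set of $\ell$ which satisfy it. For
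example, $\{P>Q\}x$ is the restriction of $x$ to
$\{\ell:P(\ell)>Q(\ell)\}$.

\begin{lem}\label{Lcut}
Let $E$ be $X$ or $X^*$. For each family $\cF$ and $\vp>0$ there is a
family $\cG$ with the following property. For every finitely supported
$x\in B_E$ there is $Q\in\cG$ such that
$$\|\{P>Q\}x\|\leq\vp\quad\text{for all }P\in\cF.$$
\end{lem}

\begin{proof}
We use induction on the rank. If $\cF=\{\emptyset\}$, take
$Q=\emptyset$. Otherwise let $\cG_q$ work for $\partial_q\cF$ and
$\vp2^{-q-1}$. Let $\cH$ consist of the sets $\{q_1<\dots<q_r\}$ for
which some $x\in B_E$ satisfies $\|(q_{j-1},q_j]x\|\geq\vp/2$ for all
$j\leq r$, where $q_0=0$. This collection is closed under subsets. If
it contained all initial segments of an infinite set, a coordinatewise
limit of the corresponding vectors would contradict bounded
completeness. So $\cH$ is a family. Put $\cG=\cH[(\cG_q)]$.

Given $x$, choose $q_1<\dots<q_r$ in turn, each minimal with
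$\|(q_{j-1},q_j]x\|\geq\vp/2$, for as long as possible. Put
$q_{r+1}=\infty$. Then $\|(q_{j-1},q_j)x\|<\vp/2$ for $j\leq r+1$. For
$j\leq r$, let $G_j\in\cG_{q_j}$ be given by the induction hypothesis
for $x$. Set
$$Q=\bigcup_{j\leq r}\big(\{q_j\}\cup(G_j\cap(q_j,\infty))\big)\in\cG.$$
Note that $Q(\ell)\geq\max(q_j,G_j(\ell))$ whenever $\ell\geq q_j$.

Let $P\in\cF$ be nonempty, with $q_{j-1}<\min P\leq q_j$, and suppose
that $P(\ell)>Q(\ell)$. Then $\ell\geq\min P$ and $\ell\notin Q$. So
either $\ell\in(q_{j-1},q_j)$, or $\ell\in(q_i,q_{i+1})$ for some
$i\geq j$. In the second case the set $P_i=P\cap(q_i,\infty)$ belongs
to $\partial_{q_i}\cF$, and $P_i(\ell)=P(\ell)>G_i(\ell)$. Therefore
$\|\{P>Q\}x\|\leq\vp/2+\sum_i\vp2^{-q_i-1}\leq\vp$.
\end{proof}

Let $(x_i)$ be a normalized block sequence in $X$. For
$\ell\in\supp x_i$ put $\mu(\ell)=\min\supp x_i$. A
\emph{$\cG$-vector} over $(x_i)$ is a normalized vector
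$\sum_{i\in F}a_ix_i$ with $\{\min\supp x_i:i\in F\}\in\cG$. Its
coefficients satisfy $|a_i|\leq1$.

\begin{lem}\label{Lsel}
For each family $\cF$ and $\vp>0$ there is a family $\cG=\cG(\cF,\vp)$
with the following property. Let $(x_i)$ be a normalized block
sequence, let $c:\bigcup\supp x_i\to\N$ be a function, and let
$\eta_r\to0$. Assume that, as $y$ ranges over the $\cG$-vectors,
\begin{equation}\label{Eband}
\limsup_{y\to\infty}\|\{r<c\leq L\}y\|\leq\eta_r
\quad\text{for all }r,L\in\N.
\end{equation}
Then for all $r,d\in\N$ there are $\cG$-vectors $y$, arbitrarily far
out, such that for all $P\in\cF$
$$\|\{\mu\leq P+d\}y\|\leq\vp\quad\text{and}\quad
\|\{r<c\leq P+d\}y\|\leq\vp+\eta_r.$$
If $\cF\subset\cA_N$, then $\cG\subset\cA_{N'}$ for some $N'$
depending only on $X$, $N$ and $\vp$.
\end{lem}

\begin{proof}
Again we use induction on the rank. If $\cF=\{\emptyset\}$, take
$\cG=\cA_1$ and $y=x_i$ with $i$ large. Otherwise use \eqref{Ecot} to
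choose $n=n(\vp)$ such that any $n$ successive normalized blocks have
a sum of norm at least $8/\vp$. Put
$$\cG_q=\cG(\partial_q\cF,1/n)\quad\text{and}\quad\cG=\cA_n[(\cG_q)].$$
The last assertion of the lemma follows by induction on $N$, since
$\partial_q\cA_N\subset\cA_{N-1}$.

A $\cG_q$-vector supported after $q$ is a $\cG$-vector, so
\eqref{Eband} also holds for each $\cG_q$. Choose $r'>r$ with
$\eta_{r'}<1/n$, and let $q_0$ be large. We choose $y_1<\dots<y_n$ in
turn, writing $q_j=\max\supp y_j$. By the induction hypothesis and
\eqref{Eband}, we can take $y_j$ to be a $\cG_{q_{j-1}}$-vector
supported after $q_{j-1}+d$ such that, for all
$P\in\partial_{q_{j-1}}\cF$,
\begin{gather*}
\|\{\mu\leq P+d\}y_j\|\leq1/n,\qquad
\|\{r'<c\leq P+d\}y_j\|\leq2/n,\\
\|\{r'<c\leq q_{j-1}+d\}y_j\|\leq1/n.
\end{gather*}
Then $y=\sum y_j/\|\sum y_j\|$ is a $\cG$-vector.

Let $P\in\cF$ and put $P_j=P\cap(q_{j-1},q_j]$. We have
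$P_j\in\partial_{q_{j-1}}\cF$ for every $j$, except possibly the one
for which $P_j$ contains $\min P$. On $\supp y_j$ we have
$P(\ell)\leq\max(q_{j-1},P_j(\ell))$. Estimating the exceptional term
by $1$, we obtain
$$\|\{\mu\leq P+d\}y\|\leq\frac\vp8(1+1),\qquad
\|\{r'<c\leq P+d\}y\|\leq\frac\vp8(1+3).$$
Finally, if $q_0$ was chosen large enough, \eqref{Eband} gives
$\|\{r<c\leq r'\}y\|\leq\eta_r+\vp/2$.
\end{proof}

We now fix a \emph{scale}. It consists of families
$\cA_1=\cF_0\subset\cF_1\subset\dots$, positive numbers $\vp_n(q)$,
and, for every normalized block $x$ of $X$ or of $X^*$, sets
$$\{\min\supp x\}=Q_0(x)\subset Q_1(x)\subset\dots,$$
such that the following hold for $n\geq1$.
\begin{enumerate}
\item[(S1)] $Q_n(x)\in\cF_n$ and $\min Q_n(x)=\min\supp x$.
\item[(S2)] $\|\{P>Q_n(x)\}x\|\leq\vp_n(\min\supp x)$ for all
$P\in\cF_{n-1}$.
\item[(S3)] $\sum_{q\in G}\vp_n(q)\leq2^{-n}$ for all $G\in\cF_{n-1}$.
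In particular, $\vp_n(q)\leq2^{-n}$.
\item[(S4)] $\cF_n$ contains $\cF_{n-1}[\cF_{n-1}]$ and
$\cG(\cF_{n-1},2^{-n})$.
\end{enumerate}
To construct a scale, take $\vp_n(q)=2^{-n-q}$. Given $\cF_{n-1}$, let
$\cG_q$ satisfy Lemma~\ref{Lcut} for $\cF_{n-1}$ and $\vp_n(q)$ in
both $X$ and $X^*$. If $\min\supp x=q$ and $Q\in\cG_q$ is the set
provided for $x$, put
$Q_n(x)=Q_{n-1}(x)\cup(Q\cap[q,\infty))$. Then
$Q_n(x)(\ell)\geq Q(\ell)$ on $\supp x$, which gives (S2). Let $\cF_n$
be any family containing $2(\cF_{n-1}\cup\cA_1[(\cG_q)])$ and the two
families in (S4).

Call $h:\N_0\to\N_0$ a \emph{contraction} if it is nondecreasing and
satisfies $h(t)\leq t/2$ and $h(t+2)\leq h(t)+1$ for all $t$. The
\emph{orbit} of $\ell$ under $h$ is the sequence $t_0=\ell$,
$t_{j+1}=h(t_j)$. It decreases strictly until it reaches $0$.

\begin{defn}
Let $x$ be a normalized block of $X$ or $X^*$, and let
$\ell\in\supp x$. Put
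$$h_{x,\ell}(t)=\#\{n\geq1:\ Q_n(x)(\ell)+2n\leq t\}.$$
The \emph{$x$-orbit} of $\ell$ is its orbit under $h_{x,\ell}$. The
\emph{colour} $c_x(\ell)$ is the last positive term of this orbit.
\end{defn}

The numbers $Q_n(x)(\ell)+2n$ increase by at least $2$ at each step.
Hence $h_{x,\ell}$ is a contraction, and for $n\geq1$
\begin{equation}\label{Eh}
h_{x,\ell}(t)\geq n\iff Q_n(x)(\ell)+2n\leq t.
\end{equation}
Moreover, $h_{x,\ell}$ vanishes on $[0,\min\supp x]$. Thus
\begin{equation}\label{Elast}
\text{a term $t$ of the $x$-orbit of $\ell$ with
$0<t\leq\min\supp x$ equals $c_x(\ell)$.}
\end{equation}
The point of using contractions is that errors do not accumulate along
orbits. We write $k\vee t=\max(k,t)$.

\begin{lem}\label{Lorb}
Let $k,e\in\N$, and let $h,h'$ be contractions with
$|k\vee h(t)-k\vee h'(t)|\leq e$ for all $t$. Let $(t_j)$ and $(u_j)$
be the orbits of the same point under $h$ and $h'$. Then
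$|k\vee t_j-k\vee u_j|\leq2e$ for all $j$.
\end{lem}

\begin{proof}
The function $g=k\vee h'$ satisfies $g(k\vee t)=g(t)$. It also
satisfies $|g(t)-g(u)|\leq e$ whenever $|t-u|\leq2e$. So, by
induction,
\[
|k\vee t_{j+1}-k\vee u_{j+1}|
\leq|k\vee h(t_j)-g(t_j)|+|g(k\vee t_j)-g(k\vee u_j)|\leq2e.\qedhere
\]
\end{proof}

For a finite interval $W\subset\N$ define a seminorm
$\rho_W\leq\|\cdot\|$ on $X$ by
$$\rho_W(x)=\sup\Big\{\sum_{\ell\in\supp f,\ c_f(\ell)\in W}
|f_\ell(x_\ell)|:\ f\text{ is a normalized block of }X^*\Big\}.$$
These seminorms detect colours.

\begin{lem}\label{Ldual}
Let $4\leq a\leq b$, and let $x\in X$ be a normalized block with
$\min\supp x\geq b+2$. Then
\begin{align*}
\|\{a\leq c_x\leq b\}x\|&\leq\rho_{[a-2,b+2]}(x)+2^{4-a},\\
\rho_{[a,b]}(x)&\leq\|\{a-2\leq c_x\leq b+2\}x\|+2^{4-a}.
\end{align*}
\end{lem}

\begin{proof}
Put $k=a-3$. For a normalized block $f\in X^*$ let
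$$B=\bigcup_{n\geq k}
\big(\{Q_n(f)>Q_{n+1}(x)\}\cup\{Q_n(x)>Q_{n+1}(f)\}\big).$$
Apply (S2) to $x$ for the first set in each pair, and to $f$ for the
second. This gives
$\sum_{\ell\in B}|f_\ell(x_\ell)|\leq2^{1-k}=2^{4-a}$.

Let $\ell\in(\supp x\cap\supp f)\setminus B$. By \eqref{Eh} we have
$|k\vee h_{x,\ell}-k\vee h_{f,\ell}|\leq1$. Since $a-2>k$,
Lemma~\ref{Lorb} shows that if one of the two orbits of $\ell$ meets
$[a,b]$, then the other meets $[a-2,b+2]$.

If $c_f(\ell)\in[a,b]$, it follows from \eqref{Elast} that
$c_x(\ell)\in[a-2,b+2]$. This proves the second inequality. For the
first, we may assume that $A=\{a\leq c_x\leq b\}$ is nonempty. Take
$f$ supported in $A$ with $f(x)=\|Ax\|$. Then $\min\supp f\geq b+2$,
so \eqref{Elast} gives $c_f(\ell)\in[a-2,b+2]$ for all
$\ell\in\supp f\setminus B$.
\end{proof}

A similar argument compares a vector with the blocks from which it is
built.

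\begin{lem}\label{Ltrans}
Let $k\geq1$, and let $y=\sum_{i\in F}a_ix_i$ be an $\cF_k$-vector
over a normalized block sequence $(x_i)$, with all $a_i\neq0$. There
is a set $B$ with $\|By\|\leq2^{1-k}$ such that the following holds.
If $i\in F$ and $\ell\in\supp x_i\setminus B$, then the $x_i$-orbit
$(t_j)$ and the $y$-orbit $(u_j)$ of $\ell$ satisfy
$$|k\vee t_j-k\vee u_j|\leq4\quad\text{for all }j.$$
\end{lem}

\begin{proof}
For $n\geq k$ the set $R_n=\bigcup_{i\in F}Q_n(x_i)$ belongs to
$\cF_n[\cF_n]\subset\cF_{n+1}$. Put
$$B_n=\{R_n>Q_{n+2}(y)\}\cup\bigcup_{i\in F}
\big(\supp x_i\cap\{Q_n(y)>Q_{n+1}(x_i)\}\big).$$
By (S2) and (S3),
$$\|B_ny\|\leq2^{-n-2}+\sum_{i\in F}\vp_{n+1}(\min\supp x_i)
\leq2^{-n}.$$
Let $B=\bigcup_{n\geq k}B_n$. For $\ell\in\supp x_i\setminus B$ and
$n\geq k$ we have
$$Q_n(x_i)(\ell)\leq Q_{n+2}(y)(\ell)\quad\text{and}\quad
Q_n(y)(\ell)\leq Q_{n+1}(x_i)(\ell).$$
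By \eqref{Eh}, $|k\vee h_{x_i,\ell}-k\vee h_{y,\ell}|\leq2$. Now apply
Lemma~\ref{Lorb}.
\end{proof}

\begin{defn}\label{Dtame}
Let $(x_i)$ be a normalized block sequence. For $\ell\in\supp x_i$ put
$c(\ell)=c_{x_i}(\ell)$. With $y$ ranging over the $\cF_k$-vectors
over $(x_i)$, let
$$\eta^k_r=\sup_{L}\ \limsup_{y\to\infty}\|\{r<c\leq L\}y\|.$$
We call $(x_i)$ \emph{tame} if $\lim_{r\to\infty}\eta^k_r=0$ for every
$k$.
\end{defn}

\begin{prop}\label{Pcol}
Let $(x_i)$ be tame and let $k\geq2$. Then $[x_i]$ contains normalized
blocks $z$, arbitrarily far out, with
$$\|\{c_z\notin[k-1,k+4]\}z\|\leq2^{2-k}.$$
\end{prop}

\begin{proof}
We begin with a weaker statement, valid for every tame sequence.

\begin{claim*}
If $r\geq k\geq2$, there are normalized blocks $y\in[x_i]$,
arbitrarily far out, with
$\|\{c_y\notin[k-1,r+4]\}y\|\leq2^{2-k}+\eta^k_r$.
\end{claim*}

By (S4) we may apply Lemma~\ref{Lsel} with $\cF=\cF_{k-1}$,
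$\vp=2^{-k}$, $\eta_r=\eta^k_r$ and $d=2k+4$. We obtain an
$\cF_k$-vector $y$, which we take with $\min\supp y\geq r+4$. Put
$P=Q_{k-1}(y)\in\cF_{k-1}$, and let $B$ be given by
Lemma~\ref{Ltrans}. The restriction of $y$ to
$$B\cup\{\mu\leq P+d\}\cup\{r<c\leq P+d\}$$
has norm at most $2^{2-k}+\eta_r^k$.

Take $\ell\in\supp y$ outside this set, say $\ell\in\supp x_i$. Let
$(t_j)$ and $(u_j)$ be its $x_i$-orbit and its $y$-orbit. Since
$t_0=\ell>r$, there is a last $j$ with $t_j>r$. By \eqref{Elast},
either $t_j=c(\ell)$ or $t_j>\mu(\ell)$. In both cases
$t_j>P(\ell)+2k+4$. Lemma~\ref{Ltrans} therefore gives
$$u_j>Q_{k-1}(y)(\ell)+2k,$$
and so $u_{j+1}\geq k-1$ by \eqref{Eh}. The same lemma gives
$u_{j+1}\leq(k\vee t_{j+1})+4\leq r+4$. By \eqref{Elast} we have
$c_y(\ell)=u_{j+1}$, and the claim follows.

For each $j\in\N$, use the claim with $j+1$ in place of $k$ and with
$r$ large. We obtain normalized blocks $y_1<y_2<\dots$ in $[x_i]$ with
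$$\|\{c_{y_j}<j\}y_j\|\leq2^{2-j}.$$
Let $c'$ equal $c_{y_j}$ on $\supp y_j$. If $j_0>L$, then every
normalized block $y$ of $[y_j:j\geq j_0]$ satisfies
$\|\{c'\leq L\}y\|\leq\sum_{j\geq j_0}2^{2-j}$. Hence all the numbers
$\eta^k_r$ of the sequence $(y_j)$ vanish. To finish, apply the claim
to $(y_j)$ with $r=k$.
\end{proof}

\section{Proofs of the main results}\label{S3}

\begin{proof}[Proof of Theorem~\ref{T2}]
Arbitrary distortability is an isomorphic invariant. By
Theorem~\ref{Tknown} and Lemma~\ref{Lstab}(a), we may pass to a
subspace and renorm. So assume that $X$ has a normalized
$1$-unconditional asymptotic $\ell_p$ basis and has $D$-bounded
distortion.

Fix $M\in\N$. Let $\cT$ be the tree of finite block sequences with
rational coordinates such that any $M$ disjointly supported vectors in
their span satisfy the $\ell_p$ estimate with constant $4D$. We show
that $\cT$ has an infinite branch.

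Let $\cF$ be a spreading family. By Proposition~\ref{Pind}, after
discarding finitely many basis vectors, there is a block subspace
$[y_i]$ in which all $(\cF,M)$-systems satisfy the $\ell_p$ estimate
with constant $2D$. If $F\in\cF$, then
$\{\min\supp y_i:i\in F\}\in\cF$. So the estimate holds for any $M$
disjointly supported vectors in the span of $(y_i)_{i\in F}$. Choose
rational vectors $z_i$ with $|y_i|\leq|z_i|\leq2|y_i|$ coordinatewise.
By $1$-unconditionality, $(z_i)_{i\in F}\in\cT$ for every $F\in\cF$.

Thus $\cT$ contains subtrees of arbitrarily large countable rank.
Since $\cT$ is countable, it is not well-founded. An infinite branch
spans a block subspace in which any $M$ disjointly supported vectors
satisfy the $\ell_p$ estimate with constant $4D$.

The hypotheses on $X$ pass to block subspaces. We can therefore find
such subspaces $Y_1\succ Y_2\succ\dots$ for $M=1,2,\dots$. A diagonal
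block sequence is $1$-unconditional and strongly asymptotic $\ell_p$
with constant $4D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Suppose that $X$ has no subspace satisfying (a), (b) or (c). By
Theorem~\ref{T2} and Lemma~\ref{Lstab}(a), we may assume that $X$ has
$D$-bounded distortion and a $1$-unconditional basis which is strongly
asymptotic $\ell_p$ for some $p<\infty$.

Among $M+N$ disjointly supported vectors, at least $M$ are supported
after $N$. Since $p<\infty$, it follows that \eqref{Ecot} holds. In
particular the basis is boundedly complete. As $X$ does not contain
$\ell_1$, the basis is also shrinking, and $X$ is reflexive
\cite[Section~1.c]{LT}. Fix a scale for $X$.

For $Y\prec X$ and a finite interval $W$, let $\rho^+_W(Y)$ and
$\rho^-_W(Y)$ be the upper and lower limits of $\rho_W(y)$ as
$y\to\infty$ through the normalized blocks of $Y$. Choose $Y=[x_i]$
which stabilizes all the functions $\rho_W^+$ and $1-\rho_W^-$. Apply
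$D$-bounded distortion to the norms $\rho_W+\delta\|\cdot\|$ and let
$\delta\to0$. We get
$$\rho^+_W(Y)\leq D\rho^-_W(Y)\quad\text{for all }W.$$
Let $\sigma^+(a,b)$ and $\sigma^-(a,b)$ be the upper and lower limits
of $\|\{a\leq c_y\leq b\}y\|$ as $y\to\infty$ through the normalized
blocks of $Y$. The two inequalities of Lemma~\ref{Ldual} give
\begin{equation}\label{Epm}
\sigma^+(a,b)\leq D\big(\sigma^-(a-4,b+4)+2^{7-a}\big)
\quad\text{for }6\leq a\leq b.
\end{equation}

We have $\sup_b\sigma^-(a,b)\to0$ as $a\to\infty$. Otherwise there
would be $\eta>0$ and infinitely many disjoint intervals $[a,b]$ with
$\sigma^-(a,b)>\eta$. For any $n$, a normalized block of $Y$ far
enough out would then have $n$ disjoint restrictions of norm greater
than $\eta$, contrary to \eqref{Ecot}. By \eqref{Epm} we conclude that
\begin{equation}\label{Ezero}
\lim_{a\to\infty}\ \sup_{b\geq a}\sigma^+(a,b)=0.
\end{equation}

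Next we show that $(x_i)$ is tame. Let $c$ be as in
Definition~\ref{Dtame}. Fix $k$, and let $L>r\geq k+4$. Let $y$ be an
$\cF_k$-vector over $(x_i)$ with $\min\supp y\geq L+4$. Then $y$ is
also an $\cF_{r-4}$-vector. Apply Lemma~\ref{Ltrans} with $r-4$ in
place of $k$, and use \eqref{Elast}. Outside a set $B$ with
$\|By\|\leq2^{5-r}$, we find that $r<c(\ell)\leq L$ implies
$r-3\leq c_y(\ell)\leq L+4$. Therefore
$$\eta^k_r\leq\sup_{L>r}\sigma^+(r-3,L+4)+2^{5-r},$$
and this tends to $0$ by \eqref{Ezero}.

Proposition~\ref{Pcol} now gives $\sigma^+(k-1,k+4)\geq1-2^{2-k}$ for
all $k\geq2$. This contradicts \eqref{Ezero}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Johnson and Zheng \cite{JZ} proved that a separable uniformly convex
space with the unconditional tree property embeds into a uniformly
convex space with an unconditional FDD. Arbitrary distortability
passes to subspaces, so it suffices to prove the first statement.

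Let $X$ be superreflexive, renormed so that its FDD is
$1$-unconditional. Both $X$ and $X^*$ have finite cotype, so both
satisfy \eqref{Ecot}.

We first check that $X$ has a scale with $\cF_n=\cA_{N_n}$ for some
integers $N_n$. If $\cF=\cA_N$ in Lemma~\ref{Lcut}, take
$Q=\{q_1<\dots<q_r\}$, where the $q_j$ are chosen in turn, for as long
as possible, each minimal with $\|(q_{j-1},q_j]x\|\geq\vp/N$. The set
$\{P>Q\}$ lies in the at most $N$ gaps of $Q$ which meet $P$, so
$\|\{P>Q\}x\|\leq\vp$. By \eqref{Ecot}, $r$ is bounded independently
of $x$. Now construct the scale with $\vp_n(q)=2^{-n}/N_{n-1}$, which
satisfies (S3) and does not depend on $q$. By the last assertion of
Lemma~\ref{Lsel}, all sets which $\cF_n$ must contain have bounded
cardinality. So we may take $\cF_n=\cA_{N_n}$.

For this scale, every normalized block sequence $(x_i)$ has a tame
subsequence. Indeed, pass to a subsequence for which
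$$\lambda(r,L)=\lim_i\|\{r<c_{x_i}\leq L\}x_i\|$$
exists for all $r$ and $L$. As in the preceding proof, \eqref{Ecot}
gives $\sup_L\lambda(r,L)\to0$ as $r\to\infty$. An $\cF_k$-vector has
at most $N_k$ terms, so $\eta^k_r\leq N_k\sup_L\lambda(r,L)\to0$.

Fix $k\geq10$ and consider the equivalent norm
$$|x|=\rho_{[k-3,k+6]}(x)+2^{-k}\|x\|.$$
In any block subspace, Proposition~\ref{Pcol} applied with $k$ and
with $2k$ provides normalized blocks $z$ and $z'$, respectively, both
supported after $k+8$. Since $k+8<2k-1$, Lemma~\ref{Ldual} gives
$$|z|\geq1-2^{2-k}-2^{5-k}\geq\tfrac12,\qquad
|z'|\leq2^{2-2k}+2^{7-k}+2^{-k}\leq2^{8-k}.$$
Hence $X$ is $2^{k-9}$-distortable for every $k\geq10$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
By Theorem~\ref{T1}, it suffices to show that each of (i)--(iii)
excludes a subspace $Y$ with an unconditional asymptotic $c_0$ basis.
Such a $Y$ contains $\ell_\infty^n$'s uniformly, which is impossible
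under (i).

Under (ii), some normalized block sequence of $Y$ would be equivalent
to a block sequence of $X$. Sums of $n$ of its terms, taken far out,
would have norms which are both bounded and of order $n^{1/p}$. This
is a contradiction.

For (iii) we recall why $Y$ has summable Szlenk index
(cf.~\cite{KOS}). Renorm $Y$ so that its basis is $1$-unconditional,
and let $C$ be its asymptotic $c_0$ constant. The basis is shrinking,
since $Y$ does not contain $\ell_1$. Suppose that $B_{Y^*}$ is not
exhausted by $n$ Szlenk derivations with parameters
$\vp_1,\dots,\vp_n$. A gliding hump argument gives blocks
$f_1<\dots<f_n$ in $Y^*$, arbitrarily far out, with
$\sum\|f_j\|\geq\frac14\sum\vp_j$ and $\|\sum f_j\|\leq3$. Choose unit
vectors $y_j$ with $\supp y_j\subset\supp f_j$ and $f_j(y_j)=\|f_j\|$.
Evaluating $\sum f_j$ at $\sum y_j$ yields $\sum\vp_j\leq12C$.

The final statement of the corollary follows from (i) and from James's
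theorem that a space containing $\ell_1$ is not distortable.
\end{proof}

\end{document}
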